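# The Hanna Neumann inequality for arbitrary free products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Dicks–Ivanov conjecture, which predicts the sharp form of the Hanna Neumann inequality in an arbitrary free product of groups. We prove it in the strengthened form and for all subgroups of finite Kurosh rank. More generally, we determine the optimal Hanna Neumann constant of every countable group acting on a tree with finite edge stabilizers. We also show that compressed subgroups of such groups are strongly inert. The proofs use no orderability, no residual finiteness and no case of the Atiyah conjecture.

## 1. Introduction

Steinberg [St] settled a conjecture of Karrass and Solitar by extending a theorem on intersections of subgroups from free groups to subgroups of finite Kurosh rank in arbitrary free products. We make the same extension for the strengthened Hanna Neumann inequality of Friedman [Fr] and Mineyev [Mi].

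Let $G=\Phi*\bigl(\ast_{i\in I}G_i\bigr)$, where $\Phi$ is free. By Kurosh's theorem, a subgroup $H$ is the free product of a free group and of nontrivial subgroups of conjugates of the $G_i$. The *Kurosh rank* $\kappa(H)$ is the rank of that free group plus the number of other factors. Put $\bar\kappa=\max(0,\kappa-1)$. If there are no other factors, $H$ is called *factor-free*, and $\kappa(H)$ is its ordinary rank.

Let $q\in[3,\infty]$ be the least order greater than $2$ of a finite subgroup of $G$, with $q=\infty$ if there is none. Put $\theta=q/(q-2)$, read as $1$ when $q=\infty$. Put $\beta=2$ if $G$ has an involution, and $\beta=1$ otherwise.

### Previous results

* Dicks and Ivanov [DI1] proved that $\bar\kappa(H\cap K)\le 2\theta\,\bar\kappa(H)\bar\kappa(K)$ for finitely generated factor-free subgroups. They showed that the constant cannot be less than $\beta\theta$ if $G$ has a noncyclic factor-free subgroup. They **conjectured that $\beta\theta$ is the correct constant**. Ivanov [Iv1] extended their upper bound to subgroups of finite Kurosh rank.
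* Antolín, Martino and Schwabrow [AMS] obtained the constant $1$ when all factors are right-orderable. For general torsion-free factors the best known constant was $2$.
* Dicks and Ivanov [DI2] proved the conjecture for $C_3*C_3$. For $C_p*C_p$ they replaced the factor $2$ by a smaller one that tends to $2$ as $p\to\infty$. Ivanov [Iv2] singles out $C_p*C_p$, with $p\ge5$ prime, as the basic open case with torsion.
* For a group with a free subgroup of index $n$, Klyachko, Ponfilenko and Zakharov [KP, KZ] obtained the constant $n$. For $C_p*C_p$ this gives $p$, whereas the conjecture predicts $p/(p-2)$. Bounds for actions with finite edge stabilizers appear in [LS].

### New results

**Theorem A.** *For all subgroups $H,K$ of finite Kurosh rank in any free product $G$,*
$$\sum_{HgK\in H\backslash G/K}\bar\kappa(H\cap gKg^{-1})\le\beta\theta\,\bar\kappa(H)\,\bar\kappa(K).$$

This proves the Dicks–Ivanov conjecture. In particular, the constant is $1$ for every torsion-free free product, and $p/(p-2)$ for $C_p*C_p$ with $p$ an odd prime.

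Now let $G$ act on a tree $T$ without inversions and with finite edge stabilizers. A subgroup $L$ is *tame* if it acts with finite quotient on some subtree $T_L$. With the convention $1/\infty=0$, put
$$\chi(L)=\sum_{v\in L\backslash VT_L}\frac1{|L_v|}-\sum_{e\in L\backslash ET_L}\frac1{|L_e|},\qquad \bar\chi(L)=\max(0,-\chi(L)).$$
This does not depend on $T_L$: when $T_L$ is enlarged, the new vertices correspond equivariantly to the new edges. Assume that some tame subgroup has $\bar\chi>0$, and put
$$\delta=\inf\{\bar\chi(L): L\le G\text{ tame},\ \bar\chi(L)>0\}.$$

**Theorem B.** *If $G$ is countable and $H,K$ are tame, then all $H\cap gKg^{-1}$ are tame and*
$$\delta\sum_{HgK}\bar\chi(H\cap gKg^{-1})\le\bar\chi(H)\,\bar\chi(K).$$

Taking $H=K$ shows that $\delta$ is optimal for every such action. For a finitely generated virtually free group acting properly, tame means finitely generated and $\chi$ is the rational Euler characteristic. A free subgroup of index $n$ gives $\delta\ge1/n$, so Theorem B contains the bounds of [KP, KZ] for these groups.

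**Theorem C.** *If $G$ is countable, the following are equivalent for a tame subgroup $H$.*

1. *$H$ is compressed: $\bar\chi(H)\le\bar\chi(L)$ for every tame $L\ge H$.*
2. *$H$ is strongly inert: $\sum_{HgK}\bar\chi(H\cap gKg^{-1})\le\bar\chi(K)$ for every tame $K$.*

For free groups this is Jaikin-Zapirain's solution [JZ] of a problem of Dicks and Ventura.

### Method

Following Mineyev, we attach to a subtree its Hilbert space of square-summable flows. Fix $H$, and let $k$ be the best constant for which the sum in Theorem B is at most $k\bar\chi(K)$. Here we allow $K$ to be replaced by an invariant measure on subtrees, like a subset current of [KN]. A variant of Ivanov's linear programming method [Iv2] shows that $k$ is attained.

We then sample trees from an extremal measure, one after another. The key point, Lemma 5, is that the linear dependence of a new tree on the earlier ones is again accounted for by subtrees, so the definition of $k$ applies to it. Consequently, the flows spanned inside the translates of $T_H$ grow in dimension at least $k$ times as fast as those spanned in $T$. The first dimension is at most $\bar\chi(H)$. A zero–one law shows that the second has limit at least $\delta$. Hence $k\delta\le\bar\chi(H)$.

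Studying the kernel of a summation map was suggested by [Fr]. Our blocks are analogues of the $L^2$-closures of [JZ]. We use no theorem from [Fr], [Mi] or [JZ].

## 2. Flows and dimension

Except in the reductions of Section 3, we assume that $G$ is countable and acts on $T$ without inversions, with finite edge stabilizers and finitely many orbits of edges. Let $E$ be the edge set. Fix a $G$-invariant set $D$ of vertices containing every vertex with infinite stabilizer.

Choose an invariant orientation, and let $\epsilon(v,e)=\pm1$ according as $e$ ends or starts at $v$. Write
$$\nabla f(e)=\sum_{v\in e}\epsilon(v,e)f(v),\qquad \operatorname{div}\xi(v)=\sum_{e\ni v}\epsilon(v,e)\xi(e).$$
All Hilbert spaces are real.

### Forests

A *forest* $F$ is a set of edges of $T$, together with their endpoints, in which each vertex is marked *inner* or *terminal*. Terminals must lie in $D$, and every vertex of infinite degree in $F$ must be terminal. A *marked tree* is a nonempty connected forest. Put $d_F(v)=\deg_F(v)$ for inner $v$, and $d_F(v)=\infty$ for terminal $v$. The *flow space* of $F$ is
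$$W(F)=\{\xi\in\ell^2(F):\operatorname{div}\xi(v)=0\text{ for every inner }v\}\subseteq\ell^2(E).$$

Intersections and unions of forests are formed on edges. A vertex of $F\cap F'$ is terminal if it is terminal in both. Thus $W(F\cap F')=W(F)\cap W(F')$. A vertex of a union is terminal if it is terminal in some member or has infinite degree. Thus the flow space of a union contains that of each member.

Let $\mathcal P(F)$ be the Hilbert space of functions $u$ on the vertices of $F$ that vanish on terminals and satisfy
$$\|u\|_F^2:=\sum_{e\in F}\sum_{v\in e}u(v)^2<\infty.$$
The map $\nabla:\mathcal P(F)\to\ell^2(F)$ is bounded, and the indicators of inner vertices span a dense subspace of $\mathcal P(F)$. Hence
$$\ell^2(F)\ominus W(F)=\overline{\nabla\mathcal P(F)}.\tag{1}$$

### Dimension

Let $G$ act on a standard $\sigma$-finite measure space $(Y,\mu)$, preserving $\mu$. For an invariant function $\phi\ge0$ on $Y\times E$, put
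$$\mathbf M(\phi)=\sum_{e\in G\backslash E}\frac1{|G_e|}\int\phi(y,e)\,d\mu(y).$$
For invariant $\phi\ge0$ on $Y\times E\times E$ we have the *mass transport* identity (compare [AL])
$$\mathbf M\Bigl(\sum_{e'}\phi(y,e,e')\Bigr)=\mathbf M\Bigl(\sum_{e'}\phi(y,e',e)\Bigr).$$
Indeed, both sides equal the sum of $|G_e\cap G_{e'}|^{-1}\int\phi(y,e,e')\,d\mu$ over the orbits of pairs $(e,e')$.

Suppose that each $y$ is assigned a countable collection of edge sets $(F_j)_{j\in J_y}$ and a closed subspace $V_y\subseteq\bigoplus_j\ell^2(F_j)$, measurably and equivariantly. Suppose that the *multiplicity* $n(y,e)=\#\{j:e\in F_j\}$ satisfies $\mathbf M(n)<\infty$. The von Neumann dimension of $V$ is
$$\dim V=\mathbf M\Bigl(\sum_{j:\,e\in F_j}\|\mathrm{proj}_{V_y}\mathbf 1_{j,e}\|^2\Bigr).$$
It is monotone, additive on orthogonal sums and continuous under increasing unions. Nested subspaces of equal dimension agree almost everywhere. For an equivariant measurable field of bounded operators $A$ between such spaces,
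$$\dim V=\dim\ker A+\dim\overline{AV}.\tag{2}$$
To see this, take the partial isometry in the polar decomposition of $A$, and apply mass transport to the squares of its matrix entries.

All fields below are built using closed spans, orthogonal complements, kernels and closures of images, so they are measurable. Spaces of pairs $(y,j)$ carry counting measure along the fibres. We discard invariant null sets without comment.

Given a finite-valued function $w$ on edges, call a vector *$w$-bounded* if $w$ is bounded on the set of edges where some coordinate of the vector is nonzero. Given closed subspaces $V_j\subseteq\ell^2(F_j)$, a *relation* among them is a vector $(\xi_j)\in\bigoplus_jV_j$ with $\sum_j\xi_j(e)=0$ for every $e$. The relations form a closed subspace.

**Lemma 1.** *In this setting the following hold.*

*(a) If $w(y,e)$ is invariant and finite, the $w$-bounded vectors are dense in $V_y$ for almost every $y$.*

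*(b) If $R$ is the space of relations among equivariant subspaces $V_j$, then*
$$\dim\bigoplus_jV_j=\dim R+\dim\overline{\sum_jV_j}.$$

*Proof.* (a) Let $V^{(l)}$ consist of the vectors of $V$ supported where $w\le l$. By (2), its codimension is at most $\mathbf M(n\mathbf 1_{w>l})$, which tends to $0$.

(b) Take $V=\bigoplus V_j$ and $w=n$. On $V^{(l)}$, the series $\Sigma\xi=\sum_j\xi_j$ converges in norm and $\|\Sigma\|\le\sqrt l$. Thus
$$\dim V^{(l)}=\dim R^{(l)}+\dim\overline{\Sigma V^{(l)}}.$$
By (a), these three spaces increase to dense subspaces of $V$, $R$ and $\overline{\sum V_j}$. ∎

### Families

A *family* is a space $(Y,\mu)$ as above with an equivariant measurable assignment of forests $y\mapsto F_y$, such that $\mu\{y:e\in F_y\}<\infty$ for every $e$. Its *rank* and *excess* are
$$r(Y)=\dim W(F_y),\qquad \operatorname{ex}(Y)=\mathbf M\Bigl(\mathbf 1_{e\in F_y}\sum_{v\in e}\Bigl(\frac12-\frac1{d_{F_y}(v)}\Bigr)\Bigr).$$
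The product $X\times Y$ of two families has the forests $F_x\cap F_y$.

**Lemma 2.** *We have $r(Y)\ge\operatorname{ex}(Y)$, with equality if the forests have no inner leaves.*

*Proof.* Apply Lemma 1(b) to the lines spanned by $\nabla\mathbf 1_v|_{F_y}$, for $v$ inner. Their direct sum has dimension $\mathbf M\bigl(\mathbf 1_{e\in F_y}\sum_{v\in e}1/d_{F_y}(v)\bigr)$. By (1), it follows that $r(Y)=\operatorname{ex}(Y)+\dim R$.

A relation is a function in $\mathcal P(F_y)$ that is constant on components. It can be nonzero only on a finite component without terminals, and such a component has an inner leaf. ∎

Suppose $L\le G$ preserves a marked tree $T_L$ and acts on it with finite quotient. Then $G/L$, with counting measure and the trees $gT_L$, is a family. We call it *periodic*. A vertex $v$ has infinite degree in $T_L$ exactly when $L_v$ is infinite. Counting orbits gives
$$\operatorname{ex}(G/L)=\sum_{e\in L\backslash ET_L}\frac1{|L_e|}-\sum_{\substack{v\in L\backslash VT_L\\ v\text{ inner}}}\frac1{|L_v|}.\tag{3}$$

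Sections 4–6 prove the following theorem.

**Theorem 3.** *Let $X$ be a periodic family and $Y$ a family with $r(X\times Y)>0$. Then there is a periodic family $G/L$ with $\operatorname{ex}(G/L)>0$ and*
$$\operatorname{ex}(G/L)\cdot r(X\times Y)\le r(X)\,r(Y).$$
*Moreover, for each terminal $v$ of $T_L$, the group $L_v$ is infinite or equals $G_v$.*

## 3. Deduction of Theorems A and B

In Theorem A, let $T$ be the Bass–Serre tree, which has trivial edge stabilizers. A subgroup $L$ has finite Kurosh rank exactly when it is tame. In that case $\kappa(L)-1$ is the number of edges of $L\backslash T_L$ minus the number of its vertices with trivial group.

**Reductions.** It suffices to bound the sum over finitely many distinct double cosets $Hg_iK$. Write $M_g=H\cap gKg^{-1}$.

In Theorem A we may assume that $G$ is countable. Fix Kurosh decompositions of $H$, $K$ and the $M_{g_i}$; the latter have finite Kurosh rank by [Iv1]. Choose a countable subgroup $G'$ containing the $g_i$, bases of the free parts, and a nontrivial element of every other factor. By enlarging it countably many times, arrange that whenever $G'$ contains an element of one of these groups, it contains the syllables of that element in the chosen decomposition. By normal forms, intersecting these groups with $G'$ preserves their Kurosh ranks.

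In all three theorems we may next replace $G$ by the group generated by $H$, $K$ and the $g_i$. This group is tame, so we may replace $T$ by a subtree with finite quotient. These replacements do not increase $\beta\theta$ or decrease $\delta$. We are now in the setting of Section 2.

Choose $T_H$ and $T_K$ with as few edge orbits as possible. If either is a point, every $M_g$ fixes a vertex and there is nothing to prove. Otherwise neither has a leaf, since an orbit of leaves could be removed.

Once markings are chosen, put $X=G/H$ and $Y=G/K$. The orbits of $X\times Y$ are the sets $G/M_g$, one for each double coset, with trees $T_H\cap gT_K$. Each edge lies in finitely many members of $X\times Y$, so $M_g$ has finitely many edge orbits on this tree. If the intersection has no edge, $M_g$ fixes a vertex. Thus $M_g$ is always tame.

**Proof of Theorem B.** Let $D$ be the set of vertices with infinite stabilizer. In $T_H$ and $T_K$, mark as terminal exactly the vertices of infinite degree. Lemma 2 and (3), applied to each orbit, give
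$$r(X)=\bar\chi(H),\qquad r(Y)=\bar\chi(K),\qquad r(X\times Y)\ge\sum_{HgK}\bar\chi(M_g).$$
We may assume that $r(X\times Y)>0$. For $L$ as in Theorem 3, every terminal of $T_L$ has infinite stabilizer in $L$. Hence $\operatorname{ex}(G/L)=\bar\chi(L)\ge\delta$. ∎

**Proof of Theorem A.** Let $D$ contain all vertices. In $T_H$ and $T_K$, mark as terminal the vertices with nontrivial stabilizer in $H$ and $K$, respectively. A vertex with nontrivial stabilizer in $M_g$ is then terminal in $T_H\cap gT_K$. Therefore
$$r(X)=\bar\kappa(H),\qquad r(Y)=\bar\kappa(K),\qquad r(X\times Y)\ge\sum_{HgK}\bar\kappa(M_g).$$
By Theorem 3, it remains to show that a positive value of $\operatorname{ex}(G/L)$ is at least $1/(\beta\theta)$. By (3),
$$\operatorname{ex}(G/L)=-1+\sum_{i=1}^s\Bigl(1-\frac1{n_i}\Bigr).$$
Here there is a term with $n_i=\infty$ for each terminal and each independent cycle of $L\backslash T_L$. There is also a term with $n_i=|L_v|$ for each inner vertex with nontrivial group. Positivity forces $s\ge2$.

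If $G$ has no involution, every $n_i\ge q$, so the value is at least $1-2/q=1/\theta$. In general, either some $n_i\ge q$, or all $n_i=2$ and $s\ge3$. In both cases the value is at least $1/2-1/q=1/(2\theta)$. ∎

## 4. Blocks

A forest is *$N$-thick* if it has no inner leaves and no path with $N$ consecutive inner vertices of degree $2$. A union of $N$-thick forests is $N$-thick. Indeed, a member containing one vertex of such a path in the union must contain the whole path.

**Lemma 4.** *Let $C$ be an $N$-thick marked tree, and let $f:VT\to\mathbb R$ satisfy $\nabla f\in\ell^2(E)$. Then $\nabla f\perp W(C)$ if and only if $f-f_C\in\mathcal P(C)$ for some constant $f_C$. This constant is unique, and*
$$\|f-f_C\|_C\le9N\,\|\nabla f\|_{\ell^2(C)}.\tag{4}$$

*Proof.* We use the standard passage from an isoperimetric inequality to a Poincaré inequality. Let $A$ be a finite nonempty connected set of inner vertices, and let $\partial A$ be the set of edges of $C$ leaving it. Then
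$$|\partial A|=2+\sum_{v\in A}(\deg_Cv-2).$$
The vertices of $A$ of degree at least $3$ therefore have total degree at most $3|\partial A|$. The others form at most $3|\partial A|$ paths, each with fewer than $N$ vertices. Hence $\sum_{v\in A}\deg_Cv\le6N|\partial A|$. Summing over components extends this to all finite sets of inner vertices.

Apply this to the superlevel sets of $u^2$, for finitely supported $u\in\mathcal P(C)$. By Cauchy–Schwarz,
$$\|u\|_C^2\le6N\sum_{e\in C}|\nabla(u^2)(e)|\le6\sqrt2\,N\,\|\nabla u\|_{\ell^2(C)}\|u\|_C.$$
So $\|u\|_C\le9N\|\nabla u\|_{\ell^2(C)}$ on all of $\mathcal P(C)$. Thus $\nabla$ is injective with closed image on $\mathcal P(C)$. The lemma follows from (1) and the connectedness of $C$. ∎

Let $\mathcal C$ be a countable indexed collection of $N$-thick marked trees. Put
$$U=\overline{\sum_{C\in\mathcal C}W(C)},\qquad \mathcal A=\{f:VT\to\mathbb R\ :\ \nabla f\in\ell^2(E),\ \nabla f\perp U\}.$$
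Since $T$ is a tree, $\nabla\mathcal A=U^\perp$. Lemma 4 shows that $\mathcal A$ is closed under composition with Lipschitz maps $\varphi:\mathbb R\to\mathbb R$, and that
$$(\varphi\circ f)_C=\varphi(f_C).\tag{5}$$

Call $C,C'\in\mathcal C$ equivalent if $f_C=f_{C'}$ for all $f\in\mathcal A$. The equivalence classes are the *blocks* of $\mathcal C$. Write $f_B$ for the common value on a block $B$.

A subcollection $\mathcal C'\subseteq\mathcal C$ is *admissible* if its multiplicity $n(e)$ is finite at every edge and the $n$-bounded vectors are dense in $U^\perp$.

**Lemma 5.** *Let $\mathcal C'$ be admissible. For each block $B$ of $\mathcal C$, let $F_B$ be the union of the trees in $B\cap\mathcal C'$.*

*(a) $W(F_B)\subseteq U$ for every $B$.*

*(b) There is no nonzero relation among the spaces $W(F_B)$.*

*(c) Let $C$ be any marked tree, not necessarily in $\mathcal C$. If $(\xi_B)\in\bigoplus_BW(F_B)$ and its edgewise sum $\xi$ lies in $W(C)$, then every $\xi_B$ lies in $W(C)$.*

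*Proof.* Let $\mathcal A_0$ consist of those $f\in\mathcal A$ for which $\nabla f$ is $n$-bounded. This vector space is also closed under composition with Lipschitz maps. By (4), each difference $f_B-f_{B'}$ depends continuously on $\nabla f$. Hence $\mathcal A_0$ separates the blocks. For $f\in\mathcal A_0$, (4) gives
$$\sum_B\|f-f_B\|_{F_B}^2\le81N^2\sum_en(e)\,\nabla f(e)^2<\infty.\tag{6}$$

If $v$ is a terminal of $F_B$, then $f(v)=f_B$. For a terminal of a member this holds by definition, and for a vertex of infinite degree it follows from (6). In particular, each vertex is a terminal of at most one $F_B$.

It also follows that $f-f_B\in\mathcal P(F_B)$, so $\nabla f\perp W(F_B)$ by (1). Since $\nabla\mathcal A_0$ is dense in $U^\perp$, this proves (a).

Now let $(\xi_B)\in\bigoplus_B W(F_B)$ have edgewise sum $\xi$.

*Claim.* Let $e_0$ be an edge and $T_0$ a component of $T-e_0$. If $\xi$ vanishes on $e_0$ and on all edges of $T_0$, then $\xi_B(e_0)=0$ for every $B$.

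Take $f\in\mathcal A_0$ and consider
$$\sum_{v\in T_0}\ \sum_{e\ni v}\ \sum_B\epsilon(v,e)\,\bigl(f_B-f(v)\bigr)\,\xi_B(e).\tag{7}$$
This sum converges absolutely, by (6) and Cauchy–Schwarz. We evaluate it in two ways.

First fix $v$ and $B$. Either $f_B=f(v)$, or $v$ is not a terminal of $F_B$ and so $\operatorname{div}\xi_B(v)=0$. In both cases the sum over $e$ vanishes. Thus (7) equals $0$.

Next fix $v$ and $e$. Since $\xi(e)=0$, the sum over $B$ equals $\epsilon(v,e)\sum_Bf_B\xi_B(e)$. The two contributions of each edge of $T_0$ cancel, leaving only $e_0$. Therefore
$$\sum_Bf_B\,\xi_B(e_0)=0\qquad\text{for all }f\in\mathcal A_0.$$
Only finitely many $F_B$ contain $e_0$. Some $f\in\mathcal A_0$ takes distinct values on these blocks, and by (5) we can then prescribe those values arbitrarily. The claim follows.

The claim gives (b) at once. In (c), the connectedness of $C$ lets us apply the claim to every edge outside $C$. So each $\xi_B$ is supported on $C$.

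Let $v$ be an inner vertex of $C$. Only finitely many $\xi_B$ are nonzero on edges at $v$, and their divergences at $v$ sum to $0$. All but at most one of these divergences vanish, because $v$ is a terminal of at most one $F_B$. Hence all of them vanish, which proves (c). ∎

## 5. An extremal family

Fix a periodic family $X$, with trees $T_x$, such that $r(X\times Y)>0$ for some family $Y$. The sets $X_e=\{x:e\in T_x\}$ have bounded size.

**Proposition 6.** *There is $k\in(0,\infty)$ such that*
$$r(X\times Y)\le k\,r(Y)\tag{8}$$
*for every family $Y$, with equality for some family $Y^*$ that has $r(Y^*)=1$ and consists of $N$-thick marked trees for some $N$.*

*Proof.* **Step 1: local patterns.** A *pattern* $\tau$ at a vertex $v$ consists of a marking of $v$ as inner or terminal, and labels $S_e\subseteq X_e$ for the edges at $v$, not all empty. We require the following.

* If $\tau$ is terminal, then $v\in D$.
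* If $\tau$ is inner, only finitely many labels are nonempty.
* Each $x$ occurring in a label occurs in at least two labels, unless $\tau$ is terminal and $v$ is terminal in $T_x$.

Let $d(\tau)=\infty$ if $\tau$ is terminal, and otherwise let it be the number of nonempty labels. Let $d_x(\tau)=\infty$ if $\tau$ is terminal and $v$ is terminal in $T_x$. Otherwise let it be the number of labels containing $x$. Call $\tau$ *straight* if $d(\tau)=2$. The two nonempty labels of a straight pattern are equal.

A *weighting* is a $G$-invariant Borel measure $m$ on patterns for which the numbers
$$m(v,e,S)=m\{\tau\text{ at }v:S_e=S\},\qquad S\ne\emptyset,$$
are finite. There are finitely many orbits of such triples $(v,e,S)$. The *imbalance* of $m$ is the function $m(v,e,S)-m(v',e,S)$, where $v'$ is the other end of $e$. We call $m$ *balanced* if its imbalance is zero. Summing over orbits of incident pairs $(v,e)$, and integrating over patterns at $v$ with $S_e\neq\emptyset$, define
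$$P(m)=\sum_{(v,e)}\frac1{|G_e|}\int\Bigl(\frac12-\frac1{d(\tau)}\Bigr)dm,\qquad Q(m)=\sum_{(v,e)}\frac1{|G_e|}\int\sum_{x\in S_e}\Bigl(\frac12-\frac1{d_x(\tau)}\Bigr)dm.$$
Both integrands vanish on straight patterns. On all other patterns the first is at least $1/6$. Hence $0\le Q\le3\max_e|X_e|\cdot P$. Let $k$ be the supremum of $Q/P$ over balanced weightings with $P>0$.

Given a family $Y$, let $Z_{x,y}$ be the union of the supports of all flows in $W(T_x\cap F_y)$, with the marking inherited from $T_x\cap F_y$. It has the same flow space as $T_x\cap F_y$ and has no inner leaves. Let $F'_y$ consist of the edges of all the $Z_{x,y}$, with the marking inherited from $F_y$.

The labels $S_e=\{x:e\in Z_{x,y}\}$ give a pattern at each vertex of $F'_y$. Pushing forward $\mu$ gives a balanced weighting $m$. By Lemma 2, $P(m)\le r(Y)$ and $Q(m)=r(X\times Y)$. This proves (8) and shows that $k>0$.

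**Step 2: the supremum is attained.** The *data* of a weighting are the finitely many numbers $m(v,e,S)$, $P(m)$ and $Q(m)$.

There are countably many inner patterns. Consider counting measure on an orbit of inner patterns with $d(\tau)=d$. Its numbers $m(v,e,S)$ are integers at most $d|G_e|$. Its values $P$ and $Q$ are rationals whose sizes and denominators are bounded in terms of $d$. So only finitely many data occur for each $d$. Choose one orbit for each possibility. Without changing its data, we may assume that the inner part of any weighting is supported on the chosen orbits.

Take balanced weightings $m_i$ with $P(m_i)=1$ and $Q(m_i)\to k$. Write $m_i=s_i+m'_i$, where $s_i$ is the straight part. Then $m'_i(v,e,S)\le6|G_e|$.

Pass to a subsequence on which the coefficient in $m_i'$ of each inner orbit converges. By Fatou's lemma the limits define a weighting $m^{\rm in}$. Choose $l_i\to\infty$ so slowly that the data of the part of $m'_i$ with $d(\tau)\le l_i$ converge to those of $m^{\rm in}$.

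Change the marking of all inner patterns with $d(\tau)>l_i$ to terminal. For large $i$ this is allowed, because their vertices have infinite degree in $T$ and so lie in $D$. The change preserves the numbers $m'_i(v,e,S)$, does not decrease $Q$, and alters $P$ by $O(1/l_i)$.

In the product topology, the terminal patterns at $v$ with $S_e=S$ form a compact open set, on which both integrands are continuous. Indeed, the third requirement on patterns concerns only those $x$ for which $v$ is inner in $T_x$, and each such $x$ involves finitely many edges at $v$. For all other $x$ we have $d_x=\infty$.

Passing to a further subsequence, the terminal parts converge weakly on each of these compact sets to a weighting. Add $m^{\rm in}$ to it. The resulting weighting $m'$ satisfies
$$m'(v,e,S)=\lim m'_i(v,e,S),\qquad P(m')=1,\qquad Q(m')\ge k.$$

The imbalances of the $s_i$ converge to the negative of the imbalance of $m'$. They lie in a finitely generated cone, which is closed. So there is a weighting $s$, supported on finitely many straight orbits, such that $m=m'+s$ is balanced. Choose $s$ with as few orbits in its support as possible. Then $P(m)=1$ and $Q(m)=k$.

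**Step 3: realization by trees.** For each edge $e$, define a finite measure $\mu_e$ on labelled marked trees containing $e$. Give $e$ the label $S\neq\emptyset$ with weight $m(v,e,S)$, where $v$ is either end of $e$. Then grow outwards. On first reaching a vertex along an edge $e'$ with nonempty label $S'$, draw its pattern independently from $m$ conditioned on $S_{e'}=S'$. Since $m$ is balanced, the conditioning event almost surely has positive measure.

Suppose $e$ and $e'$ meet at $v$. On trees containing both edges, $\mu_e$ and $\mu_{e'}$ agree: both draw the pattern at $v$ according to $m$ and then grow outwards. Following paths, the same holds for any two edges. So the measures $\mu_e$ glue to an invariant $\sigma$-finite measure whose distribution of patterns is $m$.

This defines a family $Y^*$ of marked trees without inner leaves. By Lemma 2, $r(Y^*)=P(m)=1$. Applying Lemma 2 to the subforests $\{e:x\in S_e\}$ gives $r(X\times Y^*)\ge Q(m)=k$.

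**Step 4: thickness.** Let $N$ be the number of orbits of triples $(v,e,S)$. Suppose that a path $v_0,e_1,v_1,\dots,e_{N+1},v_{N+1}$ in one of our trees has patterns $\tau_1,\dots,\tau_N$ at $v_1,\dots,v_N$, all in the support of $s$. Its edges all have the same label $S$. For some $i<j$, the triples $(v_{i-1},e_i,S)$ and $(v_{j-1},e_j,S)$ lie in the same orbit.

Consider the sum of the unit masses at $g\tau_l$, over all $g\in G$ and $i\le l<j$. This is a nonzero weighting whose imbalance telescopes to zero. Subtracting the largest possible multiple of it from $s$ removes an orbit from the support of $s$, a contradiction. Hence almost every tree of $Y^*$ is $N$-thick. ∎

## 6. Sampling the extremal family

Take $k$ and $(Y^*,\mu)$ from Proposition 6. We write $C$ both for a point of $Y^*$ and for its tree.

Let $\omega$ be a Poisson process on $Y^*\times(0,\infty)$ with intensity $\nu=\mu\times\mathrm{Leb}$. The group $G$ preserves its law $(\Omega,\mathbb P)$. We use the Mecke formula [LP, Chapter 4]: for measurable $\Psi\ge0$,
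$$\mathbb E\sum_{p\in\omega}\Psi(p,\omega\setminus p)=\int\mathbb E\,\Psi(p,\omega)\,d\nu(p).\tag{9}$$

Regard the second coordinate of a point as its birth time. For $0\le t\le\infty$, let $\mathcal C_t$ be the collection of trees born by time $t$, and let $n_t$ be its multiplicity. For finite $t$, the number $n_t(e)$ has finite mean. Put
$$U_t=\overline{\sum_{C\in\mathcal C_t}W(C)},\qquad a(t)=\dim U_t.$$
Then $a(t)\le t$ by Lemma 1(b), and $a(t)\to a(\infty)$ as $t\to\infty$. For each finite $t$, Lemma 1(a) shows that $\mathcal C_t$ is almost surely admissible, both in itself and in $\mathcal C_\infty$.

**Proposition 7.** $k\,a(\infty)\le r(X)$.

*Proof.* We measure in two ways how much one additional tree $C$ depends on $\mathcal C_t$. Over the space $Y^*\times\Omega$, put
$$\alpha(t)=\dim\bigl(W(C)\cap U_t\bigr).$$
Over $X\times Y^*\times\Omega$, consider those $\xi\in W(T_x\cap C)$ that are edgewise sums of $n_t$-bounded vectors in $\bigoplus_{C'\in\mathcal C_t}W(T_x\cap C')$. Let $V_t(x,C,\omega)$ be the closure of this subspace, and put $\gamma(t)=\dim V_t$.

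**Step 1: comparing the two dependences.** We show that
$$\gamma(t)\le k\,\alpha(t).\tag{10}$$
Apply Lemma 5 with $\mathcal C=\mathcal C'=\mathcal C_t$. Let $Y'$ be the space of triples $(C,\omega,B)$, with the forests $C\cap F_B$. It is a family, since the triples whose forest contains $e$ have measure at most $t\,\mu\{C:e\in C\}^2$.

For fixed $(C,\omega)$, the spaces $W(C\cap F_B)$ lie in $W(C)\cap U_t$ and have no nonzero relation, by Lemma 5(a,b). So Lemma 1(b) gives $r(Y')\le\alpha(t)$.

Now let $\xi=\sum_{C'}\xi_{C'}$ be as in the definition of $V_t$, and put $\xi_B=\sum_{C'\in B}\xi_{C'}$. Because the vector is $n_t$-bounded, these sums converge in norm, $\sum_B\|\xi_B\|^2<\infty$, and $\xi=\sum_B\xi_B$ in norm. We have $\xi_B\in W(T_x)\cap W(F_B)$, and Lemma 5(c) gives $\xi_B\in W(C)$. Therefore
$$V_t(x,C,\omega)\subseteq\overline{\sum_BW(T_x\cap C\cap F_B)}.$$
By Lemma 1(b) and (8), $\gamma(t)\le r(X\times Y')\le k\,r(Y')\le k\,\alpha(t)$.

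**Step 2: growth of the span.** The space $U_{t+h}$ is the closed span of $U_t$ and the spaces $W(C)\ominus(W(C)\cap U_t)$, for $C$ born in $(t,t+h]$. Since $r(Y^*)=1$, Lemma 1(b) and (9) give
$$a(t+h)-a(t)\le h\,(1-\alpha(t)).\tag{11}$$

**Step 3: growth of the relations.** Over $X\times\Omega$, let $R_t$ be the space of relations among the $W(T_x\cap C)$, for $C\in\mathcal C_t$. Put $\rho(t)=\dim R_t$, so $\rho(0)=0$. The direct sum of these flow spaces has dimension $t\,r(X\times Y^*)=kt$, and their span lies in $W(T_x)$. By Lemma 1(b),
$$kt-\rho(t)\le r(X).\tag{12}$$

For $0<h\le t$, project $R_t$ onto the coordinates of the trees born in $(t-h,t]$. The kernel is $R_{t-h}$. The coordinate of an $n_t$-bounded relation at a point $p=(C,s)$ lies in $V_t(x,C,\omega\setminus p)$, because it is minus the sum of the other coordinates. By Lemma 1(a), the same holds for every relation. Now (2) and (9) give
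$$\rho(t)-\rho(t-h)\le h\,\gamma(t).\tag{13}$$

**Step 4: summation.** Combining (10), (11) and (13), we obtain
$$k\bigl(a(t+h)-a(t)\bigr)\le kh-\bigl(\rho(t)-\rho(t-h)\bigr).$$
Sum over $t=h,2h,\dots,jh$ and use (12):
$$k\bigl(a((j+1)h)-a(h)\bigr)\le kjh-\rho(jh)\le r(X).$$
Let $j\to\infty$, and then let $h\to0$. ∎

**Proposition 8.** *There is a periodic family $G/L$ with $0<\operatorname{ex}(G/L)\le a(\infty)$, such that $L_v$ is infinite or equals $G_v$ for every terminal $v$ of $T_L$.*

*Proof.* Use the blocks of $\mathcal C_\infty$. Let $F_B^t$ be the union of the members of $B$ born by time $t$. For an integer $t$, let $Y_t$ be the family of pairs $(\omega,B)$ with the forests $F_B^t$. Lemmas 2, 5(a,b) and 1(b) give
$$\operatorname{ex}(Y_t)\le r(Y_t)\le a(\infty).$$

Each $F_B^t$ is $N$-thick. Cut it at all vertices other than inner vertices of degree $2$. This partitions its edges into paths of at most $N$ edges. The integrand defining the excess sums to at least $1/3$ on each path. Averaging along the paths by mass transport gives
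$$\frac1{3N}\,\mathbf M\bigl(\#\{B:e\in F_B^t\}\bigr)\le\operatorname{ex}(Y_t)\le a(\infty).\tag{14}$$

Both integrands in (14) are nonnegative and increase to their values at $t=\infty$. So (14) holds for $t=\infty$ as well. In particular, almost surely each edge lies in only finitely many of the forests $F_B^\infty$.

The multiset of these forests does not depend on the birth times. It is therefore a symmetric function of the independent, identically distributed pieces of $\omega$ in successive unit time intervals. By the Hewitt–Savage zero–one law, such a function with values in a standard Borel space is almost surely constant. Apply this to the finite multiset of forests through each edge. The whole multiset is then almost surely constant, and it is $G$-invariant because its law is.

Let $T_L$ be a component of one of these forests, and let $L$ be its stabilizer as a marked tree. Every translate of $T_L$ is a component of one of the forests. So each edge lies in finitely many translates, and $L\backslash T_L$ is finite. Since the excess integrand is nonnegative, $\operatorname{ex}(G/L)\le\operatorname{ex}(Y_\infty)\le a(\infty)$. Thickness gives $\operatorname{ex}(G/L)>0$.

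Finally, let $v$ be a terminal of $T_L\subseteq F_B^\infty$. If it has infinite degree, then $L_v$ is infinite. Otherwise $v$ is a terminal of a member of $B$, so $f_B=f(v)$ for every $f\in\mathcal A$. This determines $B$. Thus exactly one of the forests has $v$ as a terminal of finite degree. The group $G_v$ preserves that forest, and hence its component $T_L$. ∎

**Proof of Theorem 3.** By (8) and Propositions 8 and 7,
$$\operatorname{ex}(G/L)\,r(X\times Y)\le a(\infty)\,k\,r(Y)\le r(X)\,r(Y).\qquad∎$$

This completes the proofs of Theorems A and B.

## 7. Proof of Theorem C

That (2) implies (1) follows by taking $K=L$ and keeping only the trivial double coset.

Assume (1). Make the reduction to a finite quotient from Section 3, which preserves (1). Define $X=G/H$ and $Y=G/K$ as in the proof of Theorem B. We must show that $r(X\times Y)\le r(Y)$.

If $r(X)=0$, then $W(T_H)=0$ and this is clear. Otherwise $T_H$ has no leaves, is not a line and has finite quotient. So it is $N$-thick for some $N$.

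Apply Lemma 5 to $\mathcal C=\mathcal C'=(T_x)_{x\in X}$. This collection is admissible because its multiplicity is bounded. The group $G$ permutes the blocks and the forests $F_B$. Let $T_L$ be the component containing $T_H$ of the forest of the block of $T_H$, and let $L$ be its stabilizer. Then $L\ge H$. As in Proposition 8, the quotient $L\backslash T_L$ is finite.

The terminals of $T_L$ are exactly its vertices of infinite degree. Hence (3) and Lemmas 2, 5(a,b) and 1(b) give $\bar\chi(L)=\operatorname{ex}(G/L)\le\dim U$. By compression,
$$\dim\bigoplus_xW(T_x)=\bar\chi(H)\le\bar\chi(L)\le\dim\overline{\sum_xW(T_x)}.$$
Lemma 1(b) now shows that there is no nonzero relation among the $W(T_x)$. For each $y$, there is therefore none among the subspaces $W(T_x\cap T_y)$ of $W(T_y)$. A final application of Lemma 1(b) gives $r(X\times Y)\le r(Y)$. ∎
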